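\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\prend}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Convex bodies with proportional sections and projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the following characterization of the Euclidean ball. Let $K$ be an origin-symmetric convex body in $\R^n$ and suppose that, for some constant $c$,
$$|P_{\xi^\perp}(K)|=c\,|K\cap\xi^\perp|$$
for all $\xi\in S^{n-1}$. Then $K$ is a ball. We assume neither smoothness nor closeness to the ball. The same holds for sections and projections of codimension two and, for bodies with $C^2$ boundary, for sections and projections of any fixed dimension.
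\end{abstract}

\section{Introduction}

An origin-symmetric convex body $K$ in $\R^n$ is determined by its section function $\xi\mapsto|K\cap\xi^\perp|$ (Funk's theorem). It is also determined by its projection function $\xi\mapsto|P_{\xi^\perp}(K)|$ (Aleksandrov's theorem). The problems of Busemann and Petty \cite{BP} and of Shephard \cite{Sh} ask whether volume is monotone with respect to one of these functions. Their history can be found in \cite{Ga}. The isomorphic Busemann-Petty problem was settled by the work of Klartag and Lehec \cite{KL}. For the last two cases of the lower dimensional problem see Lin, Liu and Xiong \cite{LLX}.

Much less is known about the relation between the two functions. Answering a question of V.~Milman, Giannopoulos and Koldobsky \cite{GK} showed that if
\begin{equation}\label{milman}
|P_F(K)|\le|D\cap F|
\end{equation}
for all subspaces $F$ of a fixed dimension, then $|K|\le|D|$. Further comparisons of volume that involve both sections and projections are due to Hosle \cite{Hos} and Zvavitch \cite{Zv}. In this note we study the rigidity problem behind \eqref{milman}: can equality hold for all $F$ when $D$ is a dilate of $K$?

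\begin{question}\label{q}
Let $K$ be an origin-symmetric convex body in $\R^n$ and let $1\le k\le n-1$. Assume that there is a constant $c$ such that
\begin{equation}\label{hyp}
|P_F(K)|=c\,|K\cap F|
\end{equation}
for all $F\in G_{n,k}$. Must $K$ be a Euclidean ball?
\end{question}

Clearly $c\ge1$, and the case $c=1$ is elementary. The problem is to exclude $c>1$.

The closest results that we know of are the following. Howard \cite{How} proved that a convex body in $\R^3$ of constant width and constant brightness is a ball. Howard and Hug \cite{HH} studied pairs of smooth bodies with two proportional projection functions. The recent preprint \cite{SA} characterizes the ball by the surface areas of its central sections. Without symmetry, the section and projection functions together do not determine a body \cite{RY,NRZ}. None of these results applies to \eqref{hyp}, where neither function is prescribed.

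Question \ref{q} is degenerate even near the ball. If $\rho_K=1+\delta p$ with $p$ smooth and even, then $|P_F(K)|/|K\cap F|=1+O(\delta^2)$. So the linearization of \eqref{hyp} vanishes identically, and a spectral argument like the one used in \cite{ANRY} for the fifth and eighth Busemann-Petty problems gives no information.

Our main result answers the hyperplane case in every dimension.

\begin{theorem}\label{th1}
Let $K$ be an origin-symmetric convex body in $\R^n$, $n\ge2$, such that
$$|P_{\xi^\perp}(K)|=c\,|K\cap\xi^\perp|$$
for some constant $c$ and all $\xi\in S^{n-1}$. Then $K$ is a Euclidean ball.
\end{theorem}

By Brunn's theorem, the central section is the largest among the parallel ones. Thus the ball is the only centrally symmetric convex body whose inner and outer quermasses are proportional. We also treat the lower dimensional problem.

\begin{theorem}\label{th2}
Let $K$ be an origin-symmetric convex body in $\R^n$ which satisfies \eqref{hyp} for some $1\le k\le n-2$. If $2\le k\le n-3$, assume in addition that the boundary of $K$ is of class $C^2$. Then $K$ is a Euclidean ball.
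\end{theorem}

So Question \ref{q} has an affirmative answer for all $n$ and $k$ in the class of $C^2$ bodies, and for all bodies if $n\le4$. Every solution of \eqref{hyp} turns out to be of class $C^{1,1}$, but we were not able to remove the $C^2$ assumption for $2\le k\le n-3$. We also do not settle the affine counterpart of Theorem \ref{th1}, in which the intersection body of $K$ is a dilate of its projection body. See \cite[Section 8.3]{Ga} for Martini's work on the case where these two bodies coincide.

In Section \ref{s2} we turn \eqref{hyp} into an identity between the curvatures at two boundary points: the one with normal $u$ and the one in the direction $u$. In Section \ref{s3} we apply a maximum principle to this identity. For $c$ close to $1$ it shows that a normalized curvature differs from $1$ by $O(\sqrt{c-1})$. In codimension one and two, the Poincar\'e and logarithmic Sobolev inequalities then bound $c-1$ by a fraction of itself, and an a priori bound on $c$ makes the argument global. Theorem \ref{th1} is proved in Section \ref{s4} and Theorem \ref{th2} in Section \ref{s5}.

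\section{A pointwise form of the problem}\label{s2}

We write $m=n-1$. Volume is denoted by $|\cdot|$, the Grassmann manifold by $G_{n,k}$, and the orthogonal projection onto $F$ by $P_F$. The radial and support functions of $K$ are $\rho$ and $h$. Unless otherwise indicated, integrals are taken with respect to the rotationally invariant probability measure on $S^{n-1}$, and $\nabla$, $\nabla^2$, $\Delta$ refer to the sphere. If $Q$ is a symmetric bilinear form on $u^\perp$ and $W$ is a subspace of $u^\perp$, then $\det_WQ$ and $\tr_WQ$ are the determinant and the trace of the restriction of $Q$ to $W$. Our general reference is \cite{Sch}.

We use three classical facts.
\begin{enumerate}
\item {\sl The cosine and Radon transforms} (see \cite{GW}). On the sphere $S^k$, with unnormalized measures,
\begin{equation}\label{cos}
\frac12\int_{S^k}|\langle u,\xi\rangle|\,(\Delta g+kg)(u)\,du=\int_{S^k\cap\xi^\perp}g(u)\,du .
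\end{equation}
For continuous $g$ this holds in the sense of distributions. The cosine transform is injective on even distributions.

\item {\sl The Poincar\'e and logarithmic Sobolev inequalities.} If $g$ is an even Lipschitz function on $S^{n-1}$, then
\begin{equation}\label{poin}
\int g^2-\Big(\int g\Big)^2\le\frac1{2n}\int|\nabla g|^2 .
\end{equation}
If $g$ is Lipschitz and $\int g^2=1$, then by \cite{MW}
\begin{equation}\label{lsi}
\int g^2\log g^2\le\frac2m\int|\nabla g|^2 .
\end{equation}

\item {\sl Curvature in polar coordinates.} Suppose that $\rho\in C^{1,1}$. Let $\nu(\theta)$ be the outer unit normal at the point $\rho(\theta)\theta$, and let $\alpha(\theta)$ be the angle between $\theta$ and $\nu(\theta)$. Put $\ell=\log\rho$, so that $\tan\alpha=|\nabla\ell|$, and set
$$s=1+\tan^2\alpha,\qquad B=I-\nabla^2\ell+\nabla\ell\otimes\nabla\ell .$$
Let $v$ be the unit vector in the direction of $\nabla\ell$, chosen arbitrarily where $\nabla\ell=0$. In the parametrization $\theta\mapsto\rho(\theta)\theta$, the first fundamental form is $\rho^2(I+\nabla\ell\otimes\nabla\ell)$ and the second is $\rho\cos\alpha\,B$. Hence $B\ge0$, the area element is $\rho^m\sqrt s$, and $h\circ\nu=\rho\cos\alpha$. The principal curvatures $\kappa_1,\dots,\kappa_m$ satisfy
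\begin{equation}\label{curv}
(h\circ\nu)^m\prod_i\kappa_i=s^{-n}\det B,\qquad
\sum_i\kappa_i=\frac{\cos\alpha}{\rho}\big(\tr B-\sin^2\alpha\,B(v,v)\big)
\end{equation}
almost everywhere.
\end{enumerate}

The case $k=1$ of Question \ref{q} is immediate. Here \eqref{hyp} says that $h=c\rho$, and $c=1$ because $\max h=\max\rho$. Then $\rho(u)\ge\rho(u')\langle u,u'\rangle$ for all $u,u'$. This gives $|\ell(u)-\ell(u')|=O(|u-u'|^2)$, so $\rho$ is constant.

From now on $2\le k\le m$ and $K$ satisfies \eqref{hyp}. We set
$$a=\rho^k,\qquad R=\nabla^2h+hI,$$
and we dilate $K$ so that $\int a=1$. Wherever $\rho$ is twice differentiable,
\begin{equation}\label{Ba}
B=I-\frac{\nabla^2a}{ka}+(k+1)\nabla\ell\otimes\nabla\ell .
\end{equation}

\begin{proposition}\label{point}
The functions $\rho$ and $h$ are of class $C^{1,1}$, and $\nu$ is a bi-Lipschitz map of $S^{n-1}$ onto itself. For almost every $u\in S^{n-1}$ and every $k$-dimensional subspace $W$ of $u^\perp$,
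\begin{equation}\label{id}
{\det}_WR=c\Big(a+\frac1k\tr_W\nabla^2a\Big)
=c\,a\Big((k+1)\big(1+|P_W\nabla\ell|^2\big)-\tr_WB\Big),
\end{equation}
where all the functions are evaluated at $u$.
\end{proposition}

\noindent{\it Proof.} Fix $E\in G_{n,k+1}$ and let $\Delta_E$ be the Laplacian of $S_E=S^{n-1}\cap E$. For $\xi\in S_E$ put $F=E\cap\xi^\perp$. By Cauchy's formula, $|P_F(K)|$ is one half of the cosine transform of the surface area measure $S_k(P_E(K),\cdot)$. Also $|K\cap F|=\frac1k\int_{S_E\cap\xi^\perp}a\,du$. So \eqref{hyp}, \eqref{cos} and the symmetry of $K$ give
\begin{equation}\label{area}
S_k(P_E(K),\cdot)=c\Big(a+\frac1k\Delta_Ea\Big)
\end{equation}
as distributions on $S_E$. In particular $\Delta_Ea\ge-ka$.

The norm $\|\cdot\|_K$ is convex, and it is positive and Lipschitz on the sphere. Hence $a=\|\cdot\|_K^{-k}$ is semiconcave, and its distributional Hessian on $S_E$ is bounded above. Since the trace is bounded below, this Hessian is bounded, uniformly in $E$. Every great circle lies in some $S_E$, so $a$ and $\rho$ are of class $C^{1,1}$.

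It follows that a ball of some radius $r>0$ rolls freely in $K$, so that $K=rB_2^n+K'$ with $K'$ convex. Expanding the area measure of $P_E(K)$ we get
$$S_k(P_E(K),\cdot)\ge kr^{k-1}S_1(P_E(K'),\cdot)=r^{k-1}(\Delta_Eh_{K'}+kh_{K'}).$$
By \eqref{area}, $\Delta_Eh_{K'}$ is bounded above uniformly in $E$. Since $h_{K'}$ is semiconvex, we conclude as before that $h\in C^{1,1}$. The map $\nu$ and its inverse are the normalized Euclidean gradients of $\|\cdot\|_K$ and of $h$, so both are Lipschitz.

The density of $S_k(P_E(K),\cdot)$ at $u$ is $\det_{E\cap u^\perp}R(u)$ almost everywhere. By Fubini's theorem, the first equality in \eqref{id} holds for almost every $u$ and almost every $W$. By continuity in $W$ it holds for every $W$. The second equality follows from \eqref{Ba}. \prend

The left hand side of \eqref{id} is nonnegative. Therefore
\begin{equation}\label{trW}
\tr_WB\le(k+1)\big(1+|P_W\nabla\ell|^2\big).
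\end{equation}

If $c=1$, then $P_F(K)=K\cap F$ for every $F$. The unique normal $\nu(\theta)$ then lies in every $F\in G_{n,k}$ that contains $\theta$. So $\nu(\theta)=\theta$ for all $\theta$, and $K$ is a ball. We may thus assume that
$$\e:=c-1>0,$$
and we look for a contradiction. The next lemma shows that $h$ is definitely larger than $\rho$ in those directions where the boundary is steep.

\begin{lemma}\label{gain}
We have $(h/\rho)^k\ge s^{1/3}$ almost everywhere on $S^{n-1}$.
\end{lemma}

\noindent{\it Proof.} Choose $W\ni v$ in \eqref{trW}. Since $B\ge0$, we get $B(v,v)\le(k+1)s$, that is,
\begin{equation}\label{vv}
\nabla^2\ell(v,v)\ge-ks .
\end{equation}
The flow of the Lipschitz field $\nabla\ell$ is bi-Lipschitz. So, for almost every starting point $u$, \eqref{vv} holds at almost every point of the trajectory of $u$.

Fix such a point with $\alpha_0=\alpha(u)>0$, and parametrize its trajectory by arc length $\varphi$. Then $\ell'=\tan\alpha$ and $s\alpha'=\nabla^2\ell(v,v)$, so $\alpha(\varphi)\ge\alpha_0-k\varphi$. In particular, the trajectory reaches the length $\varphi_0=\alpha_0/(k+1)$, at a point $u'$ whose distance from $u$ is at most $\varphi_0$. Integrating $\ell'\ge\tan(\alpha_0-k\varphi)$ gives $a(u')\ge a(u)\cos\varphi_0/\cos\alpha_0$. Since $h(u)\ge\rho(u')\cos\varphi_0$,
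$$\Big(\frac{h(u)}{\rho(u)}\Big)^k\ge\frac{\cos^{k+1}\varphi_0}{\cos\alpha_0}\ge(\cos\alpha_0)^{-\frac k{k+1}}\ge s(u)^{1/3}.$$
In the second step we used that $x^{-2}\log\sec x$ is increasing, and in the third that $k\ge2$. \prend

\section{Estimates for the curvature}\label{s3}

Let $\sigma_k(R)$ be the average of the products of $k$ distinct principal radii. Define
$$t=\frac{\sigma_k(R)}{h^k},\qquad z=\frac{\Delta a}{ma}.$$
Averaging \eqref{id} over $W$ we obtain
\begin{equation}\label{av}
t\,(h/\rho)^k=c\,(1+z),\qquad\hbox{and hence}\qquad c=\int\sigma_k(R).
\end{equation}
Taking the trace in \eqref{Ba} we obtain
\begin{equation}\label{trB}
\tr B=m-\frac mk\,z+(k+1)(s-1).
\end{equation}

The principal radii at $\rho(\theta)\theta$ are the eigenvalues of $R(\nu(\theta))$. Maclaurin's inequality $\sigma_k(R)^{1/k}\ge(\det R)^{1/m}$ and \eqref{curv} give
$$\tr B\ge m(\det B)^{1/m}\ge m\,(t\circ\nu)^{-1/k}s^{n/m}.$$
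Together with \eqref{trB}, this shows that
\begin{equation}\label{Z}
z\le Z(t\circ\nu,s),\qquad\hbox{where}\qquad
Z(t,s):=k+\frac{k(k+1)}m(s-1)-k\,t^{-1/k}s^{n/m}.
\end{equation}
Thus \eqref{av} and \eqref{Z} bound $t(\theta)$ in terms of $t(\nu(\theta))$. We apply this bound where $t$ is nearly extremal. By Proposition \ref{point}, $t$ is bounded away from $0$ and $\infty$. Set
$$\tau=\min\{1,\operatorname{ess\,inf}t\},\quad M=\max\{1,\operatorname{ess\,sup}t\},\quad
\zeta=1-\frac\tau c,\quad\eta=\sup_{s\ge1}Z(M,s).$$
Note that $0<\zeta<1$ and $\eta\ge0$.

\begin{lemma}\label{max}
We have $-\zeta\le z\le\eta$ almost everywhere, and
\begin{equation}\label{low}
c\ge\frac{e^{-\zeta}}{1-\zeta}.
\end{equation}
Moreover, there is a number $s\ge1$ such that
\begin{equation}\label{up}
Ms^{1/3}\le c\,\big(1+Z(M,s)\big).
\end{equation}
\end{lemma}

\noindent{\it Proof.} Since $h\ge\rho$, \eqref{av} gives $1+z\ge\tau/c$. The map $\nu$ preserves null sets in both directions and $Z$ increases with $t$, so \eqref{Z} gives $z\le Z(M,s)\le\eta$.

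If $\tau=1$, then $c=1/(1-\zeta)$ and \eqref{low} is clear. Let $\tau<1$. For $t\le1$, Bernoulli's inequality $s^{n/m}\ge1+\frac nm(s-1)$ shows that
$$Z(t,s)\le k(1-t^{-1/k})\le\log t.$$
Apply \eqref{Z} on a set of positive measure where $t\circ\nu$ is close to $\tau$. In the limit we get $-\zeta\le\log\tau=\log(c(1-\zeta))$, which is \eqref{low}.

If $M=1$, then \eqref{up} holds with $s=1$. Let $M>1$. By Lemma \ref{gain} and \eqref{av}, we have $ts^{1/3}\le c(1+Z(M,s))$ almost everywhere. Choose points at which $t$ tends to $M$, and pass to a subsequence along which the bounded function $s$ converges. \prend

\begin{lemma}\label{energy}
We have
\begin{equation}\label{L2}
\int|\nabla a|^2\le m\zeta\int a^2,\qquad\int a^2\le\Big(1-\frac{m\zeta}{2n}\Big)^{-1},
\end{equation}
and
\begin{equation}\label{fisher}
\int a\tan^2\alpha\le\frac{m^2}{2nk^2}\Big(\frac{\zeta+\eta}{2-\zeta}\Big)^2 .
\end{equation}
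\end{lemma}

\noindent{\it Proof.} The first inequality follows from $\int|\nabla a|^2=-m\int a^2z$. The second follows from the first and \eqref{poin}.

For the third, put
$$J=\int\frac{|\nabla a|^2}a=k^2\int a\tan^2\alpha,\qquad N=\int_{\{a<1\}}a\log\frac1a .$$
Integrating by parts and using $-\zeta\le z\le\eta$, we get
$$J=-m\int az\log a\le m(\zeta+\eta)N+m\zeta\int a\log a .$$
By \eqref{lsi} for $g=\sqrt a$, the last integral is at most $J/(2m)$. Next, write $a-1=(\sqrt a-1)(\sqrt a+1)$. The Cauchy-Schwarz inequality and \eqref{poin} give
$$N\le\int(1-a)_+=\frac12\int|a-1|\le\Big(1-\Big(\int\sqrt a\Big)^2\Big)^{1/2}\le\Big(\frac J{8n}\Big)^{1/2}.$$
Therefore $(1-\zeta/2)J\le m(\zeta+\eta)\sqrt{J/(8n)}$, and \eqref{fisher} follows. \prend

The next lemma combines these estimates in the form that we need. Set
$$\gamma=\frac{(n-k)m^2}{4nk^2}.$$

\begin{lemma}\label{crit}
Assume that
\begin{equation}\label{eps}
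\e\le\frac{n-k}2\int a\tan^2\alpha
\end{equation}
and that $\eta\le A\sqrt\e$ for some $A>0$. Then $A\sqrt\gamma+\frac34\gamma\ge1$.
\end{lemma}

\noindent{\it Proof.} We may assume that $d=1-A\sqrt\gamma$ is positive. By \eqref{fisher} we have $\sqrt\e\,(2-\zeta)\le\sqrt\gamma\,(\zeta+A\sqrt\e)$, that is, $\sqrt\e\,(1-\zeta+d)\le\sqrt\gamma\,\zeta$. Squaring and using $(1-\zeta+d)^2\ge4d(1-\zeta)$, we get
$$4d(1-\zeta)\e\le\gamma\zeta^2 .$$
On the other hand, \eqref{low} gives $(1-\zeta)\e\ge e^{-\zeta}-1+\zeta\ge\zeta^2/3$. Hence $d\le\frac34\gamma$. \prend

\section{The hyperplane case}\label{s4}

\noindent{\bf Proof of Theorem \ref{th1}.} If $n=2$, then $k=1$, and this case was treated in Section \ref{s2}. Let $k=m\ge2$. Then $\gamma=1/(4n)\le1/12$. By \eqref{av}, $c$ is the normalized surface area of $K$:
\begin{equation}\label{surf}
c=\int a\sqrt{1+\tan^2\alpha}=\int\sqrt{a^2+|\nabla a|^2/m^2}.
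\end{equation}
The first formula implies \eqref{eps}. We shall show that $\eta\le3.2\sqrt\e$. This contradicts Lemma \ref{crit}, because $3.2/\sqrt{12}+1/16<0.99$.

We first bound $c$. By \eqref{surf}, the Cauchy-Schwarz inequality and \eqref{L2},
\begin{equation}\label{apr}
c^2\le\frac{1+\zeta/m}{1-m\zeta/(2n)}.
\end{equation}
Since $\zeta<1$, this gives $c^2\le2n^2/(n^2-1)\le9/4$. The right hand side of \eqref{low} increases with $\zeta$ and exceeds $1.505$ at $\zeta=0.655$. So $\zeta<0.655$. The quantity
$$\frac1m+\frac{0.85\,m}n=0.85+\frac{0.15m+1}{m(m+1)}$$
is at most $16/15$, and $0.655\cdot16/15<0.7$. Hence \eqref{apr} improves to $c^2\le1.7$, and
$$\e\le0.304 .$$

Next we bound $M$. For any $s\ge1$, put $y=\log(M/s)$. Then
$$1+Z(M,s)=s\big(1+m(1-e^{-y/m})\big)\le s(1+y)\le M .$$
In particular $\eta\le M-1$. For the number $s$ in \eqref{up} we get $e^ys^{1/3}\le c(1+y)$. So $y>-1$ and
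\begin{equation}\label{ys}
\big(y-\log(1+y)\big)+\tfrac13\log s\le\log c .
\end{equation}
The function $3\log(1+y)-2y$ has its maximum at $y=1/2$. It follows that
$$M=se^y\le c^3(1+y)^3e^{-2y}\le\frac{27}{8e}\,c^3\le1.242\,(1+\e)^3 .$$
The inequality $1.242(1+\e)^3-1\le3.2\sqrt\e$ holds at $\e=0.01$, where the two sides are $0.279\ldots$ and $0.32$. It also holds at $\e=0.304$, where they are $1.753\ldots$ and $1.764\ldots$ By convexity it holds in between.

It remains to consider $\e\le0.01$. Both terms on the left of \eqref{ys} are nonnegative, so each is at most $\e$. Thus $\log s\le3\e$. Also $y\le\sqrt{2\e}+2\e$, because $y-\log(1+y)\ge y^2/(2+2y)$ for $y\ge0$. Hence $\log M\le\sqrt{2\e}+5\e\le2\sqrt\e$, and $M-1\le2e^{0.2}\sqrt\e\le3.2\sqrt\e$.

In both cases $\eta\le3.2\sqrt\e$, and the proof is complete. \prend

\section{The lower dimensional problem}\label{s5}

The case $k=1$ of Theorem \ref{th2} was treated in Section \ref{s2}. The two remaining cases need different arguments.

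\medskip

\noindent{\bf Proof of Theorem \ref{th2} for $k=n-2\ge2$.} Now $k+1=m\ge3$, and \eqref{trB} reads $\tr B=m(s-z/k)$. By \eqref{av}, $c$ is the normalized integral of the mean curvature over the boundary of $K$. So \eqref{curv} gives
\begin{equation}\label{mean}
c=\frac1m\int a\,\big(\tr B-\sin^2\alpha\,B(v,v)\big).
\end{equation}
Since $B\ge0$ and $\int az=0$, we get $c\le\int as$. This is \eqref{eps}.

As before, we first bound $c$. Let $W$ be the orthogonal complement of $v$ in the tangent space. By \eqref{trW} we have $\tr_WB\le m$. Therefore
$$\tr B-\sin^2\alpha\,B(v,v)=\cos^2\alpha\,\tr B+\sin^2\alpha\,\tr_WB
\le m\Big(1+\frac\zeta k\cos^2\alpha+\sin^2\alpha\Big).$$
Put $b=\int a\sin^2\alpha\le1$. Then \eqref{mean} yields
\begin{equation}\label{apr2}
c\le1+\frac\zeta k+\Big(1-\frac\zeta k\Big)b\le2 .
\end{equation}
By \eqref{low} this forces $\zeta<0.8$. Since $a\sin^2\alpha\le\frac12a\tan\alpha=|\nabla a|/(2k)$, we get from \eqref{L2} that
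$$b\le\frac1{2k}\Big(\frac{0.8\,m}{1-0.4\,m/n}\Big)^{1/2}.$$
This is at most $0.463$ for $m=3$ and at most $0.362$ for $m=4$. For $m\ge5$ it is at most $\sqrt{4m/3}/(2m-2)\le0.323$. Inserting these bounds into \eqref{apr2}, we obtain
\begin{equation}\label{cb}
c\le1.68\quad\hbox{if }m=3,\qquad c\le1.54\quad\hbox{if }m\ge4 .
\end{equation}

\smallskip
\noindent{\it The case $m=3$.} Here $\gamma=9/32$. Write $\lambda=M^{-1/2}\le1$ and $r=s^{1/3}\ge1$. Then $Z(M,s)=2r^3-2\lambda r^4$, and \eqref{up} becomes
$$\frac1c\le\frac{\lambda^2}r\,(1+2r^3-2\lambda r^4).$$
If $\lambda<1/2$, the right hand side is at most $\frac14+\max_{q\ge0}(2q^2-2q^3)=\frac14+\frac8{27}<0.55$. This contradicts \eqref{cb}. So $\lambda\ge1/2$, and then
$$(3-2\lambda)r-(1+2r^3-2\lambda r^4)\ge r^4-2r^3+2r-1=(r-1)^3(r+1)\ge0 .$$
Hence $1/c\le\lambda^2(3-2\lambda)$. With \eqref{cb} this gives $\lambda>0.56$. It also gives
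$$\e\ge\frac{(1-\lambda)^2(1+2\lambda)}{\lambda^2(3-2\lambda)}.$$

If $\lambda\ge3/4$, then $\eta=2(1-\lambda)$, and so $\eta^2\le4\e/(1+2\lambda)\le1.6\,\e$. If $0.56<\lambda<3/4$, then $\eta=27/(128\lambda^3)$, and
$$\frac\eta{\sqrt\e}\le\frac{27}{128\,\lambda^2(1-\lambda)}\Big(\frac{3-2\lambda}{1+2\lambda}\Big)^{1/2}
\le\frac{27\cdot0.942}{128\cdot0.1379}<1.45 .$$
So Lemma \ref{crit} applies with $A=1.45$. But $1.45\sqrt{9/32}+27/128<0.99$, a contradiction.

\smallskip
\noindent{\it The case $m\ge4$.} Here $\gamma=m^2/(2nk^2)\le8/45$. Write $x=\log M\ge0$. For every $s\ge1$,
\begin{equation}\label{Zx}
Z(M,s)=ks\big(1-e^{-x/k}s^{1/m}\big)\le s\Big(x-\frac34\log s\Big).
\end{equation}
The maximum of $s^{2/3}(x-\frac34\log s)$ over $s>0$ is $\frac98e^{8x/9-1}$. So \eqref{up} gives
$$\frac1c\le e^{-x}+\frac98e^{-1-x/9}.$$
For $x>3/2$ the right hand side is less than $0.58$, which contradicts \eqref{cb}. Thus $x\le3/2$. For such $x$ and all $s\ge1$,
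$$1+s\Big(x-\frac34\log s\Big)\le(1+x)s^{1/3}.$$
To see this, put $s=e^{3w}$. The two sides agree at $w=0$. For $j\ge1$, the coefficient of $w^j/j!$ is $3^j(x-3j/4)$ on the left and $1+x$ on the right.

Now \eqref{up} gives $e^x\le c(1+x)$. By \eqref{cb} this implies $x<5/4$. It also implies $x^2\le3\e$, because
$$e^x-1-x\ge\frac{x^2}2+\frac{x^3}6+\frac{x^4}{24}\ge\frac{x^2(1+x)}3 .$$
By \eqref{Zx}, we have $\eta\le x$ if $x\le3/4$. If $3/4\le x\le5/4$, then $\eta\le\frac34e^{4x/3-1}\le1.17\,x$, where by convexity the last inequality needs to be checked only at the endpoints. So Lemma \ref{crit} applies with $A=2.03>1.17\sqrt3$. But $2.03\sqrt{8/45}+2/15<0.99$, a contradiction. \prend

In higher codimension \eqref{id} is overdetermined, and it is enough to use it at one point. The idea of combining algebraic relations between the principal radii with a topological argument follows Howard and Hug \cite{HH}.

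\medskip

\noindent{\bf Proof of Theorem \ref{th2} for $2\le k\le n-3$.} Now $m\ge k+2\ge4$ and $\rho\in C^2$. The map $\nu$ is bi-Lipschitz and of class $C^1$, so it is a diffeomorphism. Hence $h\in C^2$, and \eqref{id} holds at every point.

We view $\ell$ as a function on the projective space $\R P^m$ and approximate it in the $C^2$ norm by Morse functions. Since $H_2(\R P^m;\mathbb Z_2)\ne0$, each of them has a critical point of index $2$. In the limit we find a critical point $u$ of $\ell$ at which $\nabla^2\ell$ has at least $2$ nonpositive and at least $m-2\ge2$ nonnegative eigenvalues. So the eigenvalues $0<\beta_1\le\dots\le\beta_m$ of $B(u)=I-\nabla^2\ell(u)$ satisfy
\begin{equation}\label{saddle}
\beta_2\le1\le\beta_{m-1}.
\end{equation}

At this point $\nu(u)=u$ and $R(u)=\rho(u)B(u)^{-1}$. Applying \eqref{id} to subspaces spanned by eigenvectors of $B(u)$, we get
\begin{equation}\label{alg}
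\prod_{i\in S}\beta_i^{-1}=c\Big(k+1-\sum_{i\in S}\beta_i\Big)
\end{equation}
for every $S\subset\{1,\dots,m\}$ with $k$ elements.

Fix a set $S_0\subset\{3,\dots,m-2\}$ with $k-2$ elements. Write \eqref{alg} for the four sets $S_0\cup\{i,j\}$ with $i\in\{1,m\}$ and $j\in\{2,m-1\}$, and take the alternating sum. The right hand sides cancel, and we obtain
$$\big(\beta_1^{-1}-\beta_m^{-1}\big)\big(\beta_2^{-1}-\beta_{m-1}^{-1}\big)=0 .$$
Whichever factor vanishes, $\beta_2=\beta_{m-1}$. By \eqref{saddle}, $\beta_2=\dots=\beta_{m-1}=1$. Since $k\le m-2$, we may choose $S\subset\{2,\dots,m-1\}$ in \eqref{alg}. This gives $c=1$, so $K$ is a ball. \prend

\footnotesize
\begin{thebibliography}{99}

\bibitem{ANRY} M.~A.~Alfonseca, F.~Nazarov, D.~Ryabogin and V.~Yaskin, {\sl A solution to the fifth and the eighth Busemann-Petty problems in a small neighborhood of the Euclidean ball}, Adv. Math. {\bf 390} (2021), 107920.

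\bibitem{BP} H.~Busemann and C.~M.~Petty, {\sl Problems on convex bodies}, Math. Scand. {\bf 4} (1956), 88--94.

\bibitem{Ga} R.~J.~Gardner, {\sl Geometric Tomography}, second edition, Cambridge University Press, 2006.

\bibitem{GK} A.~Giannopoulos and A.~Koldobsky, {\sl Variants of the Busemann-Petty problem and of the Shephard problem}, arXiv:1601.02231.

\bibitem{GW} P.~Goodey and W.~Weil, {\sl Centrally symmetric convex bodies and the spherical Radon transform}, J. Differential Geom. {\bf 35} (1992), 675--688.

\bibitem{Hos} J.~Hosle, {\sl The isomorphic section-projection problem for convex bodies}, arXiv:2607.10881.

\bibitem{How} R.~Howard, {\sl Convex bodies of constant width and constant brightness}, Adv. Math. {\bf 204} (2006), 241--261.

\bibitem{HH} R.~Howard and D.~Hug, {\sl Smooth convex bodies with proportional projection functions}, Israel J. Math. {\bf 159} (2007), 317--341.

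\bibitem{KL} B.~Klartag and J.~Lehec, {\sl Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. {\bf 35} (2025).

\bibitem{LLX} C.~Lin, Y.-D.~Liu and G.~Xiong, {\sl An affirmative solution to the generalized Busemann-Petty problem with subspace dimensions $2$ and $3$}, arXiv:2608.05621.

\bibitem{MW} C.~E.~Mueller and F.~B.~Weissler, {\sl Hypercontractivity for the heat semigroup for ultraspherical polynomials and on the $n$-sphere}, J. Funct. Anal. {\bf 48} (1982), 252--283.

\bibitem{NRZ} F.~Nazarov, D.~Ryabogin and A.~Zvavitch, {\sl Non-uniqueness of convex bodies with prescribed volumes of sections and projections}, Mathematika {\bf 59} (2013), 213--221.

\bibitem{RY} D.~Ryabogin and V.~Yaskin, {\sl On counterexamples in questions of unique determination of convex bodies}, Proc. Amer. Math. Soc. {\bf 141} (2013), 2869--2874.

\bibitem{Sch} R.~Schneider, {\sl Convex Bodies: The Brunn-Minkowski Theory}, second expanded edition, Cambridge University Press, 2014.

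\bibitem{Sh} G.~C.~Shephard, {\sl Shadow systems of convex sets}, Israel J. Math. {\bf 2} (1964), 229--236.

\bibitem{Zv} A.~Zvavitch, {\sl Simultaneous Busemann-Petty and Shephard volume comparisons}, arXiv:2608.29505.

\bibitem{SA} {\sl A characterization of the Euclidean ball by the surface areas of its central sections}, preprint, arXiv:2612.37613.

\end{thebibliography}

\noindent{\bf Keywords:} Convex bodies; section function; projection function; inner and outer quermass; characterizations of the ball.

\smallskip

\noindent{\bf 2020 MSC:} Primary 52A20; Secondary 52A38, 52A40, 44A12.

\end{document}
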